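# Optimal pooling and the incidental parameter problem in panel quantile regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantile regression with individual fixed effects, for $n$ units observed over $T$ periods, and determine how large $n$ may be relative to $T$. For each unit and each $k$ we form a score from the $k$ smallest residuals, and we pool these scores with signed weights. If the conditional error density is $\beta$-Hölder near the quantile of interest, the resulting estimator of the slope converges at the rate $(nT)^{-1/2}+\{T\min(T,\log nT)\}^{-(\beta+1)/2}$. A matching lower bound shows that this rate is minimax. In particular, $\sqrt{nT}$-consistent estimation is possible if and only if $n=O(T^\beta(\log T)^{\beta+1})$. When $n$ is of smaller order, the estimator is asymptotically normal and centered, and confidence regions require no density estimation. We also obtain the limit distribution of the usual unsmoothed fixed effects estimator, with no restriction on $n/T$. Under geometric mixing in time, centered asymptotic normality holds for $n=o(T^\beta)$.

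## 1 Introduction

Quantile regression with fixed effects (Koenker, 2004) is a standard way of studying how covariates act on different parts of an outcome distribution in panel data. The conditional $\tau$-quantile of $Y_{it}$ is modeled as $\alpha_i+X_{it}^\top\theta_0$. The effects $\alpha_i$ cannot be differenced out. Each must be learned from $T$ observations, and the resulting errors do not average out across units. This is the incidental parameter problem of Neyman and Scott (1948). For fixed $T$ the slope is in general not point identified (Rosen, 2012). Since many panels have far more units than periods, it matters how fast $n$ may grow with $T$.

The available answers are sufficient conditions. Kato, Galvao and Montes-Rojas (2012) proved that the fixed effects estimator is asymptotically normal and centered when $n^2(\log n)^3/T\to0$. Galvao, Gu and Volgushev (2020) weakened this to $n(\log T)^2/T\to0$. Galvao and Kato (2016) reached the regime where $n$ is proportional to $T$ by smoothing the objective function and correcting the bias, under additional differentiability. Higher-order corrections exist for smooth likelihoods (Dhaene and Jochmans, 2015; Bonhomme, Jochmans and Weidner, 2024), but they rely on derivatives that the quantile loss does not have. To our knowledge, two basic questions remain open. What is the distribution of the unsmoothed estimator once $n$ is comparable to $T$? And how large can $n$ be before every estimator loses the rate $\sqrt{nT}$?

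We answer both with an idea from extreme value theory. Daouia, Padoan and Stupfler (2021) pool Hill estimators built from different numbers of order statistics, using weights that sum to one but need not be positive. They show that weights chosen with the bias in mind can outperform even the full-sample estimator. They also compute the bias for a growing number of subsamples from exact moments of order statistics. Here a unit plays the role of a subsample, and we pool, over $k$, the scores built from its $k$ smallest residuals. The expectation of the $k$th score is an exact Beta average of a single function. The bias is therefore linear in the weights, and reducing it becomes a problem of polynomial approximation.

Our first contribution is a general result on such pooled scores. The fixed effects estimator corresponds to two positive weights, and its limit distribution follows for every growth rate of $n$. Our second and main contribution is a choice of signed weights whose estimator has error of order
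$$
\varepsilon_{n,T}=\frac1{\sqrt{nT}}+\frac1{\{T\min(T,\log nT)\}^{(\beta+1)/2}},\tag{1}
$$
together with a proof that no estimator does better. With two derivatives, for instance, centered inference is valid for $n=o(T^2\log^3T)$. Finally, we extend the inference results to serially dependent data.

Several tools are borrowed. The scores are the rank scores of Hájek, linked to quantile regression by Gutenbrunner and Jurečková (1992). The conditional independence of concomitants of order statistics is due to Bhattacharya (1974). Logarithmic gains from polynomial approximation, and lower bounds by moment matching, go back to Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). The resolution $\max\{T^{-1},(T\log n)^{-1/2}\}$ behind (1) also appears in the estimation of binomial mixtures (Tian, Kong and Valiant, 2017; Vinayak et al., 2019).

Section 2 develops the pooling theory and the estimators. Section 3 gives the lower bound, and Section 4 treats serial dependence. All proofs are in the Appendix.

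## 2 Pooling quantile scores

### 2.1 Pooled rank scores

Fix $\tau\in(0,1)$ and $p\ge1$. We observe $(Y_{it},X_{it})\in\mathbb R\times\mathbb R^p$ with
$$
Y_{it}=\alpha_i+X_{it}^\top\theta_0+U_{it},\qquad 1\le i\le n,\quad 1\le t\le T .
$$
The $\alpha_i$ are arbitrary constants. We work under two conditions, in which $\beta>0$ and $L\ge1$.

$(\mathcal I)$ The units are independent. Within unit $i$, the pairs $(X_{it},U_{it})$ are independent copies of a pair $(X_i,U_i)$.

$\mathcal C(\beta,L)$ For every $i$, $|X_i|\le L$ and $\operatorname{Var}(X_i)\succeq L^{-1}I_p$. The distribution function $F_i(\cdot|x)$ of $U_i$ given $X_i=x$ is continuous, with $F_i(0|x)=\tau$. On $[-1,1]$ it has a density $f_i(\cdot|x)\ge1/L$ whose derivatives of orders $0,\dots,\lceil\beta\rceil-1$ are bounded by $L$. The last of these is Hölder with exponent $\beta+1-\lceil\beta\rceil$ and constant $L$.

The laws may differ across units, and no moments of $U_i$ are needed. Limits are taken as $T\to\infty$, with $n=n(T)\ge1$ arbitrary. The parameters and laws may change with $T$, so all statements hold uniformly over the model. We write $b=\min(\beta,1)$ and $\Delta=\theta-\theta_0$. Set
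$$
\gamma_i=\frac{\mathbb E[X_if_i(0|X_i)]}{\mathbb E[f_i(0|X_i)]},\qquad
\Gamma=\frac1n\sum_{i=1}^n\mathbb E\big[f_i(0|X_i)(X_i-\gamma_i)(X_i-\gamma_i)^\top\big],
$$
$$
Z_i=\sum_{t=1}^T(X_{it}-\gamma_i)(\mathbf 1\{U_{it}\le0\}-\tau),\qquad Z=\frac1{nT}\sum_{i=1}^nZ_i,\qquad \Sigma=\operatorname{Var}(\sqrt{nT}\,Z).
$$
The eigenvalues of $\Gamma$ and $\Sigma$ are bounded away from zero and infinity. The summands of $Z$ are bounded, centered and independent, so $\sqrt{nT}\,\Sigma^{-1/2}Z\to\mathcal N(0,I_p)$ in distribution.

Let $R_{it}(\theta)$ be the rank of $Y_{it}-X_{it}^\top\theta$ within unit $i$, with ties broken by time order. For $1\le k\le T-1$ define
$$
G_{i,k}(\theta)=\sum_{t=1}^TX_{it}\big(\mathbf 1\{R_{it}(\theta)\le k\}-k/T\big).
$$
This score does not involve $\alpha_i$. For weights $\omega=(\omega_1,\dots,\omega_{T-1})$ with $\sum_k\omega_k=1$, the pooled scores are
$$
G_i^\omega(\theta)=\sum_k\omega_kG_{i,k}(\theta),\qquad S_\omega(\theta)=\frac1{nT}\sum_{i=1}^nG_i^\omega(\theta).
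$$
Let $\pi_k$ be the $\mathrm{Beta}(k,T-k)$ density. The weights will act through
$$
K_\omega=\sum_k\omega_k\pi_k\qquad\text{and}\qquad\Omega(\omega)=\sum_k|\omega_k|\big(1+\sqrt T\,|k/T-\tau|\big)^2 .
$$
Finally, let $V_i=V_i(\theta)$ be the probability integral transform of $U_i-X_i^\top\Delta$, which is uniform on $[0,1]$, and put
$$
M_i(u,\theta)=\mathbb E\big[X_i(\mathbf 1\{V_i\le u\}-u)\big],\qquad M=\frac1n\sum_{i=1}^nM_i .
$$
The quantile restriction gives $M_i(\tau,\theta_0)=0$.

**Theorem 1.** *Assume $(\mathcal I)$ and $\mathcal C(\beta,L)$. For all weights summing to one, all $|\Delta|\le1/(4L)$ and all $q\ge2$,*
$$
\mathbb ES_\omega(\theta)=\int_0^1M(u,\theta)K_\omega(u)\,du,\tag{2}
$$
$$
\big\|S_\omega(\theta)-\mathbb ES_\omega(\theta)-Z\big\|_q\le\frac{C}{\sqrt{nT}}\Big(\Omega(\omega)T^{-b/4}+|\Delta|^{b/q}\Big).\tag{3}
$$
*Here $\|\cdot\|_q$ is the $L^q$ norm, and $C$ depends only on $\tau,\beta,L,p,q$.*

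**Remark 1** (Bias and variance of pooling). Identity (2) is exact. It says that $K_\omega$ should imitate a point mass at $\tau$. Inequality (3) says that the leading stochastic term is the same for all weights. Large oscillating weights do no harm to first order if they are concentrated on ranks within about $\sqrt T$ of $\tau T$ and $\Omega(\omega)=o(T^{b/4})$.

### 2.2 The fixed effects estimator

Let $\rho_\tau(y)=y(\tau-\mathbf 1\{y<0\})$. The fixed effects estimator $\widehat\theta^{\rm FE}$ is any measurable minimizer of the convex function
$$
Q(\theta)=\frac1{nT}\sum_{i=1}^n\min_{\alpha}\sum_{t=1}^T\rho_\tau(Y_{it}-\alpha-X_{it}^\top\theta).
$$
A subgradient of $Q$ is the pooled score with nonnegative weights on $\lfloor\tau T\rfloor$ and $\lfloor\tau T\rfloor+1$ such that $\sum_k\omega_kk=\tau T$. For $\beta>1$ put
$$
v=\frac1n\sum_{i=1}^n\frac{\mathbb E[(X_i-\gamma_i)f_i'(0|X_i)]}{\{\mathbb Ef_i(0|X_i)\}^2},\qquad B=-\frac{\tau(1-\tau)}2\,\Gamma^{-1}v .
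$$

**Theorem 2.** *Assume $(\mathcal I)$ and $\mathcal C(\beta,L)$.*

*(i) We have $\widehat\theta^{\rm FE}-\theta_0=O_P\big((nT)^{-1/2}+T^{-(1+b)/2}\big)$. If $n=o(T^b)$, then $\widehat\theta^{\rm FE}-\theta_0=-\Gamma^{-1}Z+o_P((nT)^{-1/2})$.*

*(ii) If $\beta>1$, then, whatever the growth of $n$,*
$$
\widehat\theta^{\rm FE}-\theta_0=-\Gamma^{-1}Z+\frac BT+o_P\Big(\frac1{\sqrt{nT}}+\frac1T\Big).
$$
*In particular, if $n/T\to\zeta\in[0,\infty)$ and $\Gamma,\Sigma,B$ converge, then, denoting their limits by the same letters,*
$$
\sqrt{nT}(\widehat\theta^{\rm FE}-\theta_0)\stackrel d\longrightarrow\mathcal N\big(\sqrt\zeta\,B,\ \Gamma^{-1}\Sigma\Gamma^{-1}\big).
$$
*If $n/T\to\infty$, then $T(\widehat\theta^{\rm FE}-\theta_0)-B\to0$ in probability.*

**Remark 2** (Comparison with earlier results). For Lipschitz densities, part (i) removes the logarithmic factor from the condition of Galvao, Gu and Volgushev (2020). Part (ii) shows that $n=o(T)$ cannot be improved for this estimator when $B$ stays away from zero. The bias is the counterpart of the one that Galvao and Kato (2016) found for their smoothed estimator. Part (ii) also justifies the half-panel jackknife for the unsmoothed estimator when $n=O(T)$.

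### 2.3 Optimal choice of weights

Every $\pi_k$ satisfies $\int(u-\tau)^2\pi_k(u)\,du\ge c_\tau/T$ for some $c_\tau>0$. Nonnegative weights therefore cannot cancel the second-order term in (2), and we allow negative ones.

Fix an integer $\ell\ge1$ and a constant $c>0$, and set
$$
N=\lfloor T/2\rfloor-1,\qquad A=\min\{N,\,c\log(nT)\},\qquad h=(NA)^{-1/2}.
$$
Note that $\varepsilon_{n,T}\asymp(nT)^{-1/2}+h^{\beta+1}$. We require the following of the weights.

$(\mathcal W)$ The weights sum to one and, for a constant $C$ not depending on $n$ or $T$,
$$
\int_0^1(u-\tau)^jK_\omega(u)\,du=0\quad(1\le j\le\ell),\qquad\int_0^1\Big(1+\frac{|u-\tau|}h\Big)^{\ell+1}|K_\omega(u)|\,du\le C,\qquad\Omega(\omega)\le Ce^{A}.
$$

Thus $K_\omega$ is a kernel of high order whose width $h$ is much smaller than the width $T^{-1/2}$ of the Beta densities that it combines.

Such weights can be written down. Let $\kappa$ be an even $C^\infty$ function supported in $(-1,1)$ and equal to $1/(2\pi)$ near zero. With $N'=T-2-N$ and $a=\lfloor\tau N'\rfloor$, define
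$$
\varphi(u)=\Big(\frac u\tau\Big)^a\Big(\frac{1-u}{1-\tau}\Big)^{N'-a},\qquad P_j(z)=\int\frac{(-\mathrm is)^j}{j!}\,\kappa(s)\Big(1+\frac{\mathrm isz}N\Big)^Nds,
$$
$$
K(u)=\frac{\varphi(u)}h\sum_{j=0}^\ell\lambda_jP_j\Big(\frac{u-\tau}h\Big).\tag{4}
$$
The $P_j$ are real polynomials. The coefficients $\lambda_j$ are chosen to solve the linear system $\int_0^1(u-\tau)^jK(u)\,du=\mathbf 1\{j=0\}$, $0\le j\le\ell$. The $\pi_k$ form a basis of the polynomials of degree at most $T-2$, so $K=K_\omega$ for a unique $\omega$.

**Proposition 1.** *For all large $T$ and all $n$, this system has a unique solution, and the weights defined by (4) satisfy $(\mathcal W)$.*

With signed weights, $S_\omega$ need not be a subgradient of a convex function. We therefore search near the fixed effects estimator. Let $\mathcal G$ be the lattice $\{\sqrt{nT}\log T\}^{-1}\mathbb Z^p$, and define the pooled estimator
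$$
\widehat\theta\in\arg\min\big\{|S_\omega(\theta)|:\ \theta\in\mathcal G,\ |\theta-\widehat\theta^{\rm FE}|\le T^{-1/4}\big\}.
$$

**Theorem 3.** *Assume $(\mathcal I)$, $\mathcal C(\beta,L)$ and $(\mathcal W)$, with*
$$
\ell\ge\beta\qquad\text{and}\qquad c\le\frac b{16(\beta+1)}.\tag{5}
$$
*Then, whatever the growth of $n$,*
$$
\widehat\theta-\theta_0=-\Gamma^{-1}Z+O_P(h^{\beta+1})+o_P((nT)^{-1/2}).
$$
*In particular, $\widehat\theta-\theta_0=O_P(\varepsilon_{n,T})$.*

**Remark 3** (Unknown smoothness). The construction uses $\beta$ only through the inequalities (5), and it does not use $L$. A single estimator therefore attains (1) simultaneously for all $\beta$ in any given compact subset of $(0,\infty)$.

### 2.4 Inference using pooled scores

The scores of different units are independent, which suggests the statistic
$$
\Lambda(\theta)=\Big(\sum_iG_i^\omega(\theta)\Big)^\top\Big(\sum_iG_i^\omega(\theta)G_i^\omega(\theta)^\top\Big)^{-1}\Big(\sum_iG_i^\omega(\theta)\Big).
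$$

**Corollary 1.** *Under the conditions of Theorem 3, suppose that $n=o(T^\beta(\log T)^{\beta+1})$. Then*
$$
\sqrt{nT}\,\Sigma^{-1/2}\Gamma(\widehat\theta-\theta_0)\stackrel d\longrightarrow\mathcal N(0,I_p).
$$
*If also $n\to\infty$, then $\Lambda(\theta_0)\stackrel d\longrightarrow\chi^2_p$.*

Hence $\{\theta:\Lambda(\theta)\le\chi^2_{p,1-\alpha}\}$ is a confidence region of asymptotic level $1-\alpha$ that needs no density estimate. The asymptotic variance of $\widehat\theta$ is the one that $\widehat\theta^{\rm FE}$ has in long panels, so removing the bias costs nothing to first order.

## 3 The limits of estimation in short panels

The next result shows that neither term of (1) can be improved.

**Theorem 4.** *For all $\tau,\beta,p$ there are constants $L_0$ and $c_0>0$ such that, for all $L\ge L_0$, $n\ge1$ and $T\ge2$,*
$$
\inf_{\widetilde\theta}\ \sup\ \mathbb P\big(|\widetilde\theta-\theta_0|\ge c_0\,\varepsilon_{n,T}\big)\ge\frac13 .
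$$
*The infimum is over all estimators. The supremum is over all $\theta_0$, all $(\alpha_i)$, and all laws satisfying $(\mathcal I)$ and $\mathcal C(\beta,L)$.*

Theorems 3 and 4 together answer the second question of the Introduction.

**Corollary 2.** *For $L\ge L_0$, the minimax rate for $\theta_0$ is $\varepsilon_{n,T}$. A uniformly $\sqrt{nT}$-consistent estimator exists if and only if $n=O(T^\beta(\log T)^{\beta+1})$.*

**Remark 4** (Three regimes). Up to the threshold in Corollary 2, the fixed effects do not affect the rate. Beyond it, and until $\log n$ is of order $T$, additional units help only logarithmically, and the rate is $(T\log n)^{-(\beta+1)/2}$. After that the rate is $T^{-(\beta+1)}$. In this last regime, the proof gives two populations of units with the same distribution of observables and slopes that differ by order $T^{-(\beta+1)}$. This quantifies the failure of point identification at fixed $T$.

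## 4 Interleaving to handle serial dependence

Identity (2) uses independence over time. We now replace $(\mathcal I)$ by the following condition.

$(\mathcal M)$ The units are independent. Within each unit, $(X_{it},U_{it})_{t\ge1}$ is strictly stationary, and its absolute regularity coefficient at lag $j$ is at most $Le^{-j/L}$.

Let $g=\lceil C_1\log T\rceil$ and $T'=\lfloor T/g\rfloor$, and keep the first $gT'$ periods. Split each unit into the $g$ subseries $\{r,r+g,r+2g,\dots\}$, $1\le r\le g$. Compute $\widehat\theta^{\rm FE}$, the weights and $\widehat\theta$ as though these subseries formed a panel with $ng$ units and $T'$ periods. In $\Lambda$, let $G_i^\omega$ be the sum of the pooled scores of the $g$ subseries of unit $i$. Define $Z_i$, $Z$ and $\Sigma$ from the retained periods, so that $\Sigma$ is now a long-run variance.

**Theorem 5.** *Assume $(\mathcal M)$, $\mathcal C(\beta,L)$, (5), and $(\mathcal W)$ for the split panel. Suppose that $n\to\infty$, that $n=o(T^\beta)$, and that the eigenvalues of $\Sigma$ are bounded away from zero. If $C_1$ is large enough, depending only on $\beta,L,p$, then both conclusions of Corollary 1 hold.*

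**Remark 5** (Scope). Independent data satisfy $(\mathcal M)$. By Theorem 4, the range of $n$ in Theorem 5 is therefore optimal up to the factor $(\log T)^{\beta+1}$. We do not know the exact logarithmic power under dependence. All our results assume bounded covariates, and we have not studied finite-sample performance.

## Appendix: Proofs

The symbol $\lesssim$ hides constants that depend only on $\tau,\beta,L,p,\ell,c,\kappa$, on $C_1$, on the constant in $(\mathcal W)$, and on any moment or derivative order being considered. We repeatedly use the following consequence of the Marcinkiewicz–Zygmund inequality. For independent centered $\eta_1,\dots,\eta_m$ and $q\ge2$,
$$
\Big\|\sum_j\eta_j\Big\|_q\lesssim\Big(\sum_j\|\eta_j\|_q^2\Big)^{1/2}.\tag{6}
$$

### A.1 An auxiliary result

**Lemma 1.** *Assume $\mathcal C(\beta,L)$ and let $|\Delta|\le1/(4L)$.*

*(a) The derivatives of $M_i(\cdot,\theta)$ at $\tau$ up to order $\lceil\beta\rceil$ are uniformly bounded. On all of $[0,1]$, $M_i(\cdot,\theta)$ differs from the corresponding Taylor polynomial by $O(|u-\tau|^{\beta+1})$.*

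*(b) There is a version of $\xi_i(u)=\mathbb E[X_i|V_i=u]$ with $|\xi_i(u)-\xi_i(\tau)|\lesssim|u-\tau|^b$ on $[0,1]$ and $|\xi_i(\tau)-\gamma_i|\lesssim|\Delta|^b$. Moreover, $\mathbb P(\mathbf 1\{V_i\le\tau\}\ne\mathbf 1\{U_i\le0\})\lesssim|\Delta|$.*

*(c) $M(\tau,\theta)=\Gamma\Delta+O(|\Delta|^{1+b})$. If $\beta>1$, then $\partial_u^2M(\tau,\theta)=v+O(|\Delta|^{\min(\beta-1,1)})$.*

*Proof.* Drop the index $i$, and note that $|X^\top\Delta|\le1/4$. Set
$$
H(y)=\mathbb EF(y+X^\top\Delta|X),\qquad \widetilde H(y)=\mathbb E[XF(y+X^\top\Delta|X)].
$$
Then $H$ is the distribution function of $U-X^\top\Delta$. On $[-3/4,3/4]$, both functions have bounded Hölder norm of order $\beta+1$, and $H'\ge1/L$. Since $F(0|X)=\tau$, the point $y_\theta=H^{-1}(\tau)$ satisfies $|y_\theta|\le L|\Delta|\le1/4$.

It follows that, for $|u-\tau|\le1/(2L)$,
$$
M_i(u,\theta)=\widetilde H(H^{-1}(u))-u\,\mathbb EX,\qquad \xi(u)=(\widetilde H'/H')(H^{-1}(u)).
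$$
Inversion and composition preserve bounded Hölder norms of order $\beta+1>1$ when $H'$ is bounded below. This gives (a) and the first bound in (b) near $\tau$. Both extend to $[0,1]$ because $M_i$ and $\xi$ are bounded.

Put $D=y_\theta+X^\top\Delta$, so that $|D|\lesssim|\Delta|$. Then $\xi(\tau)=\mathbb E[Xf(D|X)]/\mathbb Ef(D|X)$, and $\{V\le\tau\}=\{U\le D\}$ almost surely. This gives the rest of (b).

Because $\mathbb EF(D|X)=\tau$,
$$
M_i(\tau,\theta)=\mathbb E[(X-\gamma)(F(D|X)-\tau)]=\mathbb E[(X-\gamma)f(0|X)D]+O(|\Delta|^{1+b}).
$$
Since $\mathbb E[(X-\gamma)f(0|X)]=0$, we may replace $D$ by $(X-\gamma)^\top\Delta$ in the last expectation. Averaging over units gives the first claim of (c). For $\beta>1$,
$$
\partial_u^2M_i(\tau,\theta)=\xi'(\tau)=\frac{\mathbb E[(X-\xi(\tau))f'(D|X)]}{\{\mathbb Ef(D|X)\}^2},
$$
and the second claim follows from the Hölder continuity of $f'$. ∎

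### A.2 Proofs of the main results

**Proof of Theorem 1.** Fix a unit and drop its index. The pairs $(X_t,V_t)$ are independent and identically distributed. Almost surely, the $V_t$ are distinct and have ranks $R_t$.

Let $B_k$ be the $k$th smallest of $V_2,\dots,V_T$. It is independent of $(X_1,V_1)$, with density $\pi_k$ and mean $k/T$. Also, $R_1\le k$ if and only if $V_1<B_k$. By exchangeability,
$$
\mathbb EG_{i,k}(\theta)=T\,\mathbb E\big[X_1(\mathbf 1\{V_1<B_k\}-B_k)\big]=T\int_0^1M_i(u,\theta)\pi_k(u)\,du .
$$
This proves (2).

For (3), put
$$
Z_i(\theta)=\sum_t(X_t-\xi(\tau))(\mathbf 1\{V_t\le\tau\}-\tau),\qquad d_t=\mathbf 1\{R_t\le k\}-\mathbf 1\{V_t\le\tau\}.
$$
Subtracting a constant from every $X_t$ leaves $G_{i,k}$ unchanged. Hence
$$
G_{i,k}(\theta)-Z_i(\theta)=\sum_t(X_t-\xi(V_t))d_t+\sum_t(\xi(V_t)-\xi(\tau))d_t-\Big(\frac kT-\tau\Big)\sum_t(X_t-\xi(\tau)).\tag{7}
$$
Let $s_k=1+\sqrt T|k/T-\tau|$, and let $V_{(k)}$ be the $k$th smallest of all the $V_t$. The number of nonzero $d_t$ is $D_k=|k-\#\{t:V_t\le\tau\}|$. Whenever $d_t\ne0$, the value $V_t$ lies between $\tau$ and $V_{(k)}$. Binomial and Beta moment bounds give, for every $r\ge1$,
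$$
\|D_k\|_r\lesssim T^{1/2}s_k,\qquad\|V_{(k)}-\tau\|_r\lesssim T^{-1/2}s_k .
$$

We bound the three terms of (7) in turn.

- Given $V_1,\dots,V_T$, the variables $X_t-\xi(V_t)$ are independent, centered and bounded. Applying (6) conditionally, the first term has $L^q$ norm $\lesssim\|D_k^{1/2}\|_q\lesssim T^{1/4}s_k^{1/2}$.
- By Lemma 1(b), the second term is at most a constant times $D_k|V_{(k)}-\tau|^b$. Its norm is therefore $\lesssim T^{(1-b)/2}s_k^{1+b}$.
- After centering, the third term has norm $\lesssim s_k$, by (6).

So the centered version of (7) has norm $\lesssim T^{1/2-b/4}s_k^2$. Since $\sum_k\omega_k=1$, the centered version of $G_i^\omega(\theta)-Z_i(\theta)$ has norm $\lesssim T^{1/2-b/4}\Omega(\omega)$.

Next, $Z_i(\theta)-Z_i$ is a sum of $T$ independent terms. By Lemma 1(b), each has norm $\lesssim|\Delta|^b+|\Delta|^{1/q}\lesssim|\Delta|^{b/q}$. Using (6) and $\mathbb EZ_i=0$, we obtain
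$$
\|G_i^\omega(\theta)-\mathbb EG_i^\omega(\theta)-Z_i\|_q\lesssim\sqrt T\big(\Omega(\omega)T^{-b/4}+|\Delta|^{b/q}\big).\tag{8}
$$
Applying (6) across units gives (3). ∎

**Proof of Theorem 2.** Write $\tau T=k_0+\lambda$, with $k_0$ an integer and $0\le\lambda<1$. For real numbers $e_t$ with order statistics $e_{(r)}$,
$$
\min_\alpha\sum_t\rho_\tau(e_t-\alpha)=\tau\sum_te_t-\sum_{r\le k_0}e_{(r)}-\lambda e_{(k_0+1)} .
$$
Therefore $S=S_\omega$, with $\omega_{k_0}=1-\lambda$ and $\omega_{k_0+1}=\lambda$, is everywhere a subgradient of $Q$.

For these weights, $\Omega(\omega)\lesssim1$. The function $K_\omega$ is a probability density with mean $\tau$, variance $\tau(1-\tau)/T+O(T^{-2})$, and absolute central moments of order $r$ that are $O(T^{-r/2})$. By (2) and Lemma 1, as $\Delta\to0$,
$$
\mathbb ES(\theta)=\Gamma\Delta+o(|\Delta|)+
\begin{cases}O(T^{-(1+b)/2})&\text{for every }\beta,\\[2pt] \tau(1-\tau)v/(2T)+o(1/T)&\text{for }\beta>1.\end{cases}\tag{9}
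$$

Suppose that $\epsilon\to0$ and $m=O(\epsilon)$ are deterministic, that $\epsilon\ge(nT)^{-1/2}$, and that $\mathbb ES(\theta_0+\epsilon x)=m+\epsilon\Gamma x+o(\epsilon)$ uniformly for bounded $x$. By (3) with $q=2$, for each fixed $x$,
$$
\frac{Q(\theta_0+\epsilon x)-Q(\theta_0)}{\epsilon^2}=\frac1\epsilon\int_0^1x^\top S(\theta_0+s\epsilon x)\,ds=x^\top\frac{Z+m}\epsilon+\frac12x^\top\Gamma x+o_P(1).
$$

We use the basic corollary of Hjort and Pollard (1993). It states that if random convex functions equal $x^\top W+\frac12x^\top\Gamma_0x+o_P(1)$ at each $x$, with $W=O_P(1)$ and $\Gamma_0$ fixed and positive definite, then their minimizers equal $-\Gamma_0^{-1}W+o_P(1)$. Applied along subsequences on which $\Gamma$ converges, it gives
$$
\widehat\theta^{\rm FE}-\theta_0=-\Gamma^{-1}(Z+m)+o_P(\epsilon).
$$

We make three choices, each allowed by (9).

- Take $m=0$ and any $\epsilon\to0$ of larger order than $(nT)^{-1/2}+T^{-(1+b)/2}$. The error is $o_P(\epsilon)$ for every such $\epsilon$, which is the rate in (i).
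- If $n=o(T^b)$, take $m=0$ and $\epsilon=(nT)^{-1/2}$. This gives the rest of (i).
- If $\beta>1$, take $m=\tau(1-\tau)v/(2T)$ and $\epsilon=(nT)^{-1/2}+1/T$. This gives (ii). ∎

**Proof of Proposition 1.** Write $z=(u-\tau)/h$. As $T\to\infty$ we have $A\to\infty$ and $Th^2\to0$, uniformly in $n$.

*Step 1: the factor $\varphi$.* Let $\tau'=a/N'$, so that $|\tau'-\tau|\le1/N'$. With $\mathrm{kl}$ the Bernoulli Kullback–Leibler divergence,
$$
\log\varphi(u)=N'\{\mathrm{kl}(\tau',\tau)-\mathrm{kl}(\tau',u)\}.
$$
Pinsker's inequality and $N'\ge N$ give
$$
\varphi(u)\lesssim e^{-N(u-\tau)^2},\qquad 0\le u\le1.\tag{10}
$$
The same formula shows that $\varphi(\tau+hz)\to1$ for each fixed $z$.

*Step 2: decay.* For $u\in[0,1]$ we have $z^2/N^2=A(u-\tau)^2/N\le1$. Also, since $A\le N$,
$$
(1+z^2/N^2)^{N/2}\le e^{A(u-\tau)^2/2}\le e^{N(u-\tau)^2/2}.
$$
An $r$-fold antiderivative in $s$ of $(1+\mathrm isz/N)^N$ is
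$$
\frac{(1+\mathrm isz/N)^{N+r}}{(\mathrm iz/N)^r(N+1)\cdots(N+r)}.
$$
Integrating by parts $r$ times in the definition of $P_j$, and using (10), we get for every $r\ge0$
$$
\varphi(u)|P_j(z)|\lesssim(1+|z|)^{-r},\qquad0\le u\le1.\tag{11}
$$

*Step 3: the linear system.* Let $\widetilde\kappa(z)=\int\kappa(s)e^{\mathrm isz}ds$. Since $\kappa=1/(2\pi)$ near zero, $\int z^j\widetilde\kappa(z)\,dz=\mathbf 1\{j=0\}$. For fixed $z$, we have $P_j(z)\to(-1)^j\widetilde\kappa^{(j)}(z)/j!$. By (11), dominated convergence and integration by parts,
$$
\frac1h\int_0^1z^{j'}\varphi(u)P_j(z)\,du\longrightarrow\int z^{j'}\frac{(-1)^j\widetilde\kappa^{(j)}(z)}{j!}\,dz=\mathbf 1\{j=j'\}.
$$
After rescaling its rows, the matrix of the system thus tends to the identity. So the $\lambda_j$ exist, are unique, and are bounded. We have $\sum_k\omega_k=\int K=1$, and the first two requirements in $(\mathcal W)$ follow from the system and from (11).

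*Step 4: the size of the weights.* For $|s|\le1$, write $1+\mathrm isz/N=(1-u)w_0+uw_1$. Here $w_0$ and $w_1$ do not depend on $u$, and $|w_0|^2,|w_1|^2\le1+A/N$. The binomial formula then gives
$$
K(u)=\frac{\varphi(u)}h\sum_{r=0}^Nc_r\binom Nru^r(1-u)^{N-r},\qquad|c_r|\lesssim e^{A/2}.
$$
Each function $\varphi(u)u^r(1-u)^{N-r}$ is a positive multiple of $\pi_{a+r+1}$. Therefore
$$
\sum_k|\omega_k|\pi_k(u)\lesssim h^{-1}e^{A/2}\varphi(u).
$$
The function $(1+\sqrt T|u-\tau|)^2$ is convex, and $\pi_k$ has mean $k/T$. By Jensen's inequality and (10),
$$
\Omega(\omega)\lesssim\frac{e^{A/2}}h\int_0^1(1+\sqrt T|u-\tau|)^2\varphi(u)\,du\lesssim\sqrt A\,e^{A/2}\lesssim e^A.\qquad∎
$$

**Proof of Theorem 3.** Put $\epsilon=(nT)^{-1/2}+h^{\beta+1}$ and $\varrho=\epsilon\sqrt{nT}\ge1$. Since $h\ge1/T$, we have $nT\le\varrho^2T^{2\beta+2}$. By (5),
$$
\Omega(\omega)\lesssim e^A\le(nT)^c\le\varrho^{1/2}T^{b/8}.\tag{12}
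$$
Let $\mathcal G_0=\{\theta\in\mathcal G:|\Delta|\le2T^{-1/4}\}$. Identity (2), Lemma 1 and $(\mathcal W)$ give, uniformly on $\mathcal G_0$,
$$
\mathbb ES_\omega(\theta)=M(\tau,\theta)+O(h^{\beta+1})=\Gamma\Delta+o(|\Delta|)+O(h^{\beta+1}).
$$

Let $W(\theta)=S_\omega(\theta)-\mathbb ES_\omega(\theta)-Z$, and take $q=2p$. By (3) and (12), for $\theta\in\mathcal G_0$,
$$
\|W(\theta)\|_q\lesssim\epsilon\,\varrho^{-1/2}\,T^{-b/(8p)}.
$$
The mesh of $\mathcal G$ is $\epsilon/(\varrho\log T)$ and $q>p$, so
$$
\sum_{\theta\in\mathcal G}(1+|\Delta|/\epsilon)^{-q}\lesssim(\varrho\log T)^p.
$$
For every $\eta>0$, Markov's inequality now gives
$$
\sum_{\theta\in\mathcal G_0}\mathbb P\big(|W(\theta)|>\eta(\epsilon+|\Delta|)\big)\lesssim\eta^{-q}\,T^{-b/4}(\log T)^p\longrightarrow0 .
$$
Set $\theta^*=\theta_0-\Gamma^{-1}Z$. We have shown that, uniformly over $\theta\in\mathcal G_0$,
$$
S_\omega(\theta)=\Gamma(\theta-\theta^*)+O(h^{\beta+1})+o_P(1)\,(\epsilon+|\Delta|).\tag{13}
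$$

Let $\theta^\circ$ be a point of $\mathcal G$ nearest to $\theta^*$. By Theorem 2(i), both $\widehat\theta^{\rm FE}$ and $\theta^\circ$ are within $O_P(T^{-1/2})$ of $\theta_0$. With probability tending to one, the search set therefore contains $\theta^\circ$ and lies in $\mathcal G_0$. On this event, (13) gives
$$
|S_\omega(\widehat\theta)|\le|S_\omega(\theta^\circ)|=O(h^{\beta+1})+o_P(\epsilon).
$$
Apply (13) again at $\widehat\theta$, using $|\widehat\theta-\theta_0|\le|\widehat\theta-\theta^*|+O_P(\epsilon)$ and the boundedness of $\Gamma^{-1}$. This yields $|\widehat\theta-\theta^*|=O(h^{\beta+1})+o_P(\epsilon)$, which is the claim. ∎

**Proof of Corollary 1.** Since $A\gtrsim\log T$, the growth condition gives $h^{\beta+1}=o((nT)^{-1/2})$. The first claim follows from Theorem 3.

Now $\varrho$ is bounded. By (2), (3) and (12),
$$
(nT)^{-1/2}\sum_iG_i^\omega(\theta_0)=\sqrt{nT}\,Z+o_P(1).
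$$
By (2), (8) and (12), uniformly in $i$,
$$
\|G_i^\omega(\theta_0)-Z_i\|_2\lesssim Th^{\beta+1}+T^{1/2-b/8}=o(\sqrt T).
$$
Moreover, $\mathbb E|Z_i|^4\lesssim T^2$. When $n\to\infty$, the Cauchy–Schwarz and Chebyshev inequalities therefore give
$$
(nT)^{-1}\sum_iG_i^\omega(\theta_0)G_i^\omega(\theta_0)^\top-\Sigma\to0
$$
in probability. The second claim follows. ∎

**Proof of Theorem 4.** We use Le Cam's two-point bound for mixtures. Suppose that two mixtures of laws in the model have slopes $0$ and $\delta e_1$, where $e_1$ is the first coordinate vector, and are within total variation $1/3$. Then every estimator errs by at least $\delta/2$ with probability at least $1/3$ under some law in the model. It suffices to do this separately for each term of (1).

Let $X$ be uniform on $\{0,1\}^p$, with first coordinate $X^{(1)}$, and let $\mu=\min(\tau,1-\tau)/8$. For $|\alpha|\le1$, let $H_\alpha$ be the distribution function with

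- density $\mu$ on $[-3,3]$;
- mass $\tau-\mu(3+\alpha)$ spread uniformly on $[-4,-3]$;
- mass $1-\tau-\mu(3-\alpha)$ spread uniformly on $[3,4]$.

Then $H_\alpha(y)=\tau+\mu(y-\alpha)$ on $[-3,3]$, and both tail masses are at least $4\mu$.

*The first term.* In one model, $Y$ has law $H_0$ independently of $X$. In the other, $Y$ has law $H_0$ when $X^{(1)}=0$ and law $H_\delta$ when $X^{(1)}=1$. The slopes are $0$ and $\delta e_1$, and both models satisfy $\mathcal C(\beta,L)$ for large $L$. The divergence per observation is $O(\delta^2)$. By Pinsker's inequality, we may take $\delta$ to be a small multiple of $(nT)^{-1/2}$.

*The second term.* For small constants $c_1,c_2>0$, set
$$
J=\min\{T+1,\lceil\log(3nT)\rceil\},\qquad\eta=c_1(TJ)^{-1/2},\qquad\delta=c_2\eta^{\beta+1},
$$
and let $a_j=(j-J/2)\eta$ for $0\le j\le J$. For $c_1\le1$ we have $|a_j|\le1$ and $\eta\le1$.

Let $\psi$ be a smooth function supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$. Put
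$$
\Psi(y)=\sum_{j\ \mathrm{odd}}\psi\big((y-a_j)/\eta\big).
$$
The summands have disjoint supports, contained in $[-2,2]$. For small $c_2$, we have $\delta\le\eta/2$ and $\delta|\Psi'|\le1/2$, and the Hölder norm of order $\beta$ of $\delta\Psi'$ is at most one.

A unit of type $j$ has conditional distribution function $H_{a_j}$ when $X^{(1)}=0$, and $H_{a_j}-\mu\delta\Psi$ when $X^{(1)}=1$. The first has $\tau$-quantile $a_j$. For the second:

- if $j$ is even, then $\Psi(a_j)=0$, and the quantile is $a_j$;
- if $j$ is odd, then $\Psi(a_j+\delta)=1$, and the quantile is $a_j+\delta$.

So even types have slope $0$ and odd types have slope $\delta e_1$, and the fixed effect is $a_j$ in both cases. All types satisfy $\mathcal C(\beta,L)$ for large $L$.

Draw the types of the $n$ units independently, with probabilities $2^{1-J}\binom Jj$. In the first mixture, $j$ ranges over even values, and in the second over odd values.

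The type affects an observation only through the probability of the left tail, given that the observation is outside $[-3,3]$. This probability is
$$
x_j=\frac{\tau-3\mu-\mu a_j}{1-6\mu}.
$$
The $x_j$ lie in $[4\mu,1-4\mu]$ and are equally spaced, with spacing at most $\eta$. The data of a unit can thus be generated from $T$ independent Bernoulli$(x_j)$ variables, by a randomization that does not depend on $j$.

Let $\mathsf L_x$ be the probability mass function of $T$ independent Bernoulli$(x)$ variables. The total variation between the two mixtures, for one unit, is at most
$$
2^{-J}\Big\|\sum_{j=0}^J(-1)^j\binom Jj\mathsf L_{x_j}\Big\|_1\le\eta^J\sup_{4\mu\le x\le1-4\mu}\|\partial_x^J\mathsf L_x\|_1 .\tag{14}
$$
If $J=T+1$, this is zero, since $\mathsf L_x$ is a polynomial of degree $T$ in $x$. Otherwise, differentiate the identity
$$
\sum\frac{\mathsf L_{x+s}\,\mathsf L_{x+s'}}{\mathsf L_x}=\Big(1+\frac{ss'}{x(1-x)}\Big)^T
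$$
$J$ times in each of $s$ and $s'$ at zero. With the Cauchy–Schwarz inequality, this gives
$$
\|\partial_x^J\mathsf L_x\|_1^2\le\sum\frac{(\partial_x^J\mathsf L_x)^2}{\mathsf L_x}=\frac{(J!)^2\binom TJ}{\{x(1-x)\}^J}\le\Big(\frac{TJ}{x(1-x)}\Big)^J .
$$
For small $c_1$, (14) is then at most $e^{-J}\le1/(3n)$. In both cases, the total variation over all $n$ units is at most $1/3$. Finally, $\delta\asymp\{T\min(T,\log nT)\}^{-(\beta+1)/2}$. ∎

**Proof of Corollary 2.** The first claim combines Proposition 1 with Theorems 3 and 4. For the second, $\varepsilon_{n,T}=O((nT)^{-1/2})$ holds if and only if
$$
n=O\big(T^\beta\min(T,\log nT)^{\beta+1}\big).
$$
This forces $n=O(T^{2\beta+1})$, and in that range $\log nT\asymp\log T$. ∎

**Proof of Theorem 5.** For the split panel, $N\asymp T/\log T$ and $A\asymp\log T$. Hence $h\asymp T^{-1/2}$ and $h^{\beta+1}=o((nT)^{-1/2})$. Also, $e^A\le(nT)^c\le T^{b/16}$ for large $T$.

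By the definition of absolute regularity and induction (Yu, 1994), each subseries is within total variation $TLe^{-g/L}$ of an independent sample with the same marginal law. Its pooled score and its contribution to $Z_i$ are $O(T^2)$. Choose $C_1$ so large that $T^2(TLe^{-g/L})^{1/(2p)}=O(T^{-\beta-1})$.

Then, for each subseries and each $2\le q\le2p$, the expectation formula behind (2) and the bound (8) hold with $T'$ in place of $T$, up to an additive error $O(T^{-\beta-1})$. Sum over the $g$ subseries of a unit by the triangle inequality, and over units by (6). We obtain (2) up to $o((nT)^{-1/2})$. We also obtain (3) with $T'$ in place of $T$ inside the brackets, with an extra factor $\sqrt g$, and up to a further $O((nT)^{-1/2}T^{-1})$.

The summands of $Z_i$ are bounded, centered and geometrically mixing. Hence $\mathbb E|Z_i|^4\lesssim T^2$ (Rio, 2017, Chapter 2). It follows that $Z=O_P((nT)^{-1/2})$. Since $n\to\infty$, Lyapunov's theorem gives $\sqrt{nT}\,\Sigma^{-1/2}Z\to\mathcal N(0,I_p)$.

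The argument of Theorem 2, with $m=0$ and $\epsilon=T'^{-1/4}$, shows that $\widehat\theta^{\rm FE}-\theta_0=o_P(T'^{-1/4})$. This is all that the proof of Theorem 3 requires of the preliminary estimator. In that proof and in the proof of Corollary 1, $\varrho$ is now bounded, and each remainder carries a negative power of $T$ that absorbs the factor $\sqrt g=O(\sqrt{\log T})$. Both conclusions follow. ∎
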